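\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\Gu}{\mathbb{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\hyp}{\mathcal{R}}
\newcommand{\iso}{\mathrm{Iso}}
\newcommand{\aut}{\mathrm{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\im}{\mathrm{i}}
\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title{Automatic continuity from products of conjugacy classes}
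\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03E15, 54H11, 46L40, 46B04}

\begin{document}

\begin{abstract}
We give a criterion for automatic continuity of a Polish group, based on products of boundedly many diagonal conjugacy classes. It shows that the automorphism groups of the Cuntz algebra $\mathcal O_2$ and of the hyperfinite II$_1$ factor, and the linear isometry group of the Gurari\u\i\ space, have the automatic continuity property. This answers three questions of Sabok. The criterion also applies to all strongly self-absorbing C*-algebras, to the Poulsen simplex, and to all countable homogeneous structures with a stationary, not necessarily symmetric, independence relation. For structures with such a relation, it removes the local finiteness assumption from Sabok's theorem on metric structures.
\end{abstract}

\maketitle

\section{Introduction}

The symmetries of a separable Banach space, operator algebra or complete metric space form a Polish group under pointwise convergence. For very homogeneous objects one expects the algebraic structure of this group to determine its topology. A strong form of this is the \emph{automatic continuity property}: all homomorphisms from the group into separable topological groups are continuous.

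The property is usually established through a notion of Rosendal and Solecki \cite{RS}. A set $W\subseteq G$ is \emph{countably syndetic} if countably many of its left translates cover $G$. The group $G$ is \emph{$m$-Steinhaus} if $W^m$ is a neighborhood of the identity for every symmetric countably syndetic $W$, and \emph{Steinhaus} if this holds for some $m$. Steinhaus groups have the automatic continuity property \cite[Proposition 2]{RS}.

Kechris and Rosendal \cite{KR}, building on \cite{HHLS}, derived automatic continuity from \emph{ample generics}, that is, from comeager diagonal conjugacy classes in all finite powers of the group. Ben Yaacov, Berenstein and Melleray \cite{BBM} introduced an approximate version of this condition, which led to automatic continuity for $\aut([0,1],\lambda)$ and, in the work of Tsankov \cite{Ts}, for $U(\ell_2)$. Sabok \cite{Sa} treated the Urysohn space $\U$ and the Urysohn sphere $\U_1$. His main theorem covers complete homogeneous metric structures that have locally finite automorphisms, have the extension property, and admit weakly isolated sequences. It was simplified by Malicki \cite{Ma} and by Rosendal and Suarez \cite{RSu}.

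Sabok asked whether automatic continuity holds for the Cuntz algebra $\mathcal O_2$, the hyperfinite II$_1$ factor $\hyp$, and the Gurari\u\i\ space $\Gu$ \cite[Questions 11.1--11.3]{Sa}. These structures are only approximately homogeneous, so his theorem does not apply to them. We answer all three questions.

\begin{theorem}\label{main}
The following groups have the automatic continuity property.
\begin{enumerate}
\item $\aut(\hyp)$, and $\aut(D)$ for every strongly self-absorbing C*-algebra $D$. These groups are $126$-Steinhaus.
\item The linear isometry group of the real or complex Gurari\u\i\ space, and the affine homeomorphism group of the Poulsen simplex. These groups are $12$-Steinhaus, and so are $\iso(\U)$ and $\iso(\U_1)$.
\end{enumerate}
\end{theorem}

Part (1) includes $\mathcal O_2$, $\mathcal O_\infty$, the Jiang--Su algebra and the UHF algebras of infinite type. For $\U$ and $\U_1$, the argument of \cite{Sa} gives the exponent $24$. The open mapping theorem and the density of inner automorphisms yield the following.

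\begin{corollary}
Each group in Theorem \ref{main} has a unique Polish group topology. For the algebras in \textup{(1)}, every homomorphism from the outer automorphism group into a separable Hausdorff group is trivial.
\end{corollary}

Theorem \ref{main} comes from an abstract result. In Section \ref{sec:products} we define what it means for a Polish group to have \emph{ample $k$-products}. Informally, a product of $k$ generic diagonal conjugacy classes should be large, also when the conjugators are restricted to an open set.

\begin{theorem}\label{abstract}
A Polish group with ample $k$-products is $6k$-Steinhaus.
\end{theorem}

Ample generics imply ample $1$-products, and to obtain them one normally extends finite partial automorphisms to automorphisms of a finite structure. With more factors this is unnecessary, and a canonical way to amalgamate is enough. We use the stationary independence relations of Tent and Ziegler \cite{TZ}, in the nonsymmetric form of Li \cite{Li}; see Definition \ref{def:ind}. We write $G_A$ for the pointwise stabilizer of $A$.

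\begin{theorem}\label{independence}
Let $M$ be a complete separable metric space, and let $G\leq\iso(M)$ be a closed subgroup with a stationary independence relation. For every symmetric countably syndetic $W\subseteq G$ there is a finite $A\subseteq M$ with $G_A\subseteq W^{18}$.
\end{theorem}

\begin{corollary}\label{structures}
Let $M$ be a homogeneous structure with a stationary independence relation.
\begin{enumerate}
\item If $M$ is countable and discrete, then $\aut(M)$ is $18$-Steinhaus.
\item If $M$ is a complete metric structure that admits weakly isolated sequences in the sense of \cite[Definition 2.9]{Sa}, then $\aut(M)$ is Steinhaus.
\end{enumerate}
\end{corollary}

Part (2) is Sabok's theorem with local finiteness deleted and the extension property taken in its stationary form, which holds in all his examples. Part (1) applies to the random tournament, the ordered random graph, the generic sets with several linear orders, and the random poset. The last of these has no generic pair of automorphisms \cite{KP}. Its automatic continuity was recently obtained by Lupini \cite{Lu26}, whose preprint we know through \cite{XY}. Lupini also shows that subgroups of index less than $2^{\aleph_0}$ are open in that case. Our theorem gives this only for countable index.

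Several ideas below have precedents. The study of products of conjugacy classes by independence and Baire category is due to Lascar \cite{La} and Tent and Ziegler \cite{TZ}, who deal with one equation at a time. Here we solve infinitely many equations with common conjugators, and combine this with a diagonalization as in \cite{HHLS,KR}. Conjugating up to an error that is small in an invariant metric is the idea of \cite{BBM}. Amalgams of Banach spaces with a prescribed slack are used in \cite{KS}. The passage from $2$-norm to norm commutation in Lemma \ref{quasicentral} is a familiar device, see \cite{KiR}.

Section \ref{sec:products} introduces ample products, and Section \ref{sec:ac} proves Theorem \ref{abstract}. Section \ref{sec:ind} proves Theorem \ref{independence} and its corollary. The two parts of Theorem \ref{main} are proved in Sections \ref{sec:gurarij} and \ref{sec:algebras}. Section \ref{sec:questions} lists some questions.

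\section{Ample products}\label{sec:products}

Let $G$ be a Polish group and $k\geq1$. For $h,x\in G^k$ put
$$P(h,x)=h_1x_1h_1^{-1}\cdot h_2x_2h_2^{-1}\cdots h_kx_kh_k^{-1}.$$
For $H\subseteq G^k$ and $n\geq0$ let
$$S_n(H)=\big\{(x_i,P(h,x_i))_{i\leq n}: h\in H,\ x_1,\ldots,x_n\in G^k\big\}\subseteq (G^{k+1})^n,$$
and let $I_n(H)$ be the interior of the closure of $S_n(H)$. The same $h$ is used for all $i$.

\begin{definition}
The group $G$ has \emph{ample $k$-products} if $S_n(\{1\})\subseteq\overline{I_n(H)}$ for every $n$ and every open neighborhood $H$ of the identity in $G^k$.
\end{definition}

In that case
\begin{equation}\label{translate}
S_n(H)\subseteq\overline{I_n(H)}\quad\text{for every open }H\subseteq G^k.
\end{equation}
Indeed, for $h\in H$, the homeomorphism that replaces each $x_{ij}$ by $h_jx_{ij}h_j^{-1}$ maps $S_n(\{h\})$ onto $S_n(\{1\})$ and $S_n(H)$ onto $S_n(Hh^{-1})$.

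Ample generics give ample $1$-products. If $x\in G^n$ has a comeager class and $V$ is a neighborhood of the identity, then by the Effros theorem the $V$-conjugates of $x$ are dense in an open set $O\ni x$. Hence $O\times O\subseteq I_n(VV^{-1})$.

It is convenient to have a version of the definition in which all $k+1$ coordinates play the same role. Consider arrays $y=(y_{ij})$ of elements of $G$, with $i\leq n$ and $j\in\Z/(k+1)$. Call $y$ \emph{exact} if $y_{i0}y_{i1}\cdots y_{ik}=1$ for all $i$. Given a neighborhood $V$ of the identity, call $y$ \emph{$V$-solvable} if for every neighborhood $\Omega$ of the identity there are $v_j,t_{ij}\in G$ such that, for all $i$ and $j$,
\begin{equation}\label{cycle}
v_0^{-1}v_j\in V\qquad\text{and}\qquad (t_{ij}y_{ij})^{-1}t_{i,j+1}\in\Omega\, v_j^{-1}v_{j+1}\Omega.
\end{equation}

\begin{lemma}\label{cyclelemma}
Suppose that for all $n$ and $V$, every neighborhood of an exact array contains a nonempty open set of $V$-solvable arrays. Then $G$ has ample $k$-products.
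\end{lemma}

\begin{proof}
Identify $y$ with the point $(y_{i1},\ldots,y_{ik},y_{i0}^{-1})_{i\leq n}$. The exact arrays then form $S_n(\{1\})$. It suffices to show that $V$-solvable arrays belong to $\overline{S_n(H)}$ when $V\times\cdots\times V\subseteq H$.

By \eqref{cycle} we have $t_{ij}^{-1}t_{i,j+1}\in y_{ij}\Omega v_j^{-1}v_{j+1}\Omega$, and the product of the left sides over $j=0,\ldots,k$ is $1$. So there are $z_{ij}\in\Omega y_{ij}\Omega$ with $\prod_{j=0}^kv_jz_{ij}v_j^{-1}=1$. For $h=(v_0^{-1}v_j)_{1\leq j\leq k}$ this says that $z\in S_n(\{h\})$. As $\Omega$ shrinks, $z$ tends to $y$.
\end{proof}

\section{Automatic continuity}\label{sec:ac}

\begin{proof}[Proof of Theorem \ref{abstract}]
Let $W\subseteq G$ be symmetric and countably syndetic. By the Pettis theorem \cite[9.9]{Ke}, it is enough to show that $W^{3k}$ is comeager in some nonempty open set. Suppose not, so that $G\setminus W^{3k}$ is nonmeager in every nonempty open set.

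Since $W$ is nonmeager, there is a nonempty open $Q\subseteq G$ such that $W$ is nonmeager in every nonempty open subset of $Q$. Choose $c_1,c_2,\ldots\in G^k$ so that the sets $Wc_{n1}\times\cdots\times Wc_{nk}$ cover $G^k$. Put $Z=G^{k+1}$ and
$$Q_n=\prod_{j=1}^kc_{nj}^{-1}Qc_{nj}\times G,\qquad T_n=\prod_{j=1}^kc_{nj}^{-1}Wc_{nj}\times(G\setminus W^{3k}),$$
where the products are Cartesian. Applying the Kuratowski--Ulam theorem one coordinate at a time, we see that $T_n$ meets every set that is comeager in a nonempty open subset of $Q_n$.

Fix a complete metric on $G^k$ and a countable base $\mathcal B$ of nonempty open sets. For $H\in\mathcal B$ and $n\geq0$, let $J_n(H)$ be the set of $z\in Z^n$ for which there are $z'\in Q_{n+1}$ and $H'\in\mathcal B$ with
$$\overline{H'}\subseteq H,\qquad \operatorname{diam}H'<2^{-n},\qquad (z,z')\in I_{n+1}(H').$$

\begin{claim}
The set $J_n(H)$ is open, and it meets every nonempty open $O\subseteq I_n(H)$.
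\end{claim}

\begin{proof}
Openness is clear. Choose $h\in H$ and $z\in O\cap S_n(\{h\})$. Choose $H'\in\mathcal B$ containing $h$, with $\overline{H'}\subseteq H$ and diameter less than $2^{-n}$. The last coordinate of $Q_{n+1}$ is unrestricted, so $Q_{n+1}$ contains a point $z'=(x,P(h,x))$. Then $(z,z')\in S_{n+1}(H')$. By \eqref{translate}, the open set $O\times Q_{n+1}$ meets $I_{n+1}(H')$.
\end{proof}

Hence the set $D_n=Z^n\setminus\bigcup_{H\in\mathcal B}(I_n(H)\setminus J_n(H))$ is comeager. Call $z\in Z^n$ \emph{generic} if $z\in D_n$ and the section of $D_N$ over $z$ is comeager for every $N>n$. The empty tuple is generic. By Kuratowski--Ulam, if $z$ is generic, then $(z,z')$ is generic for comeager many $z'\in Z$.

Starting from any $H_0\in\mathcal B$, we construct $H_n\in\mathcal B$ and $z_n\in T_n$ such that $(z_1,\ldots,z_n)$ is generic and lies in $I_n(H_n)$. Such a tuple lies in $J_n(H_n)$. This gives $H_{n+1}$ of diameter less than $2^{-n}$ with $\overline{H_{n+1}}\subseteq H_n$, and a nonempty open set of $z'\in Q_{n+1}$ with $(z_1,\ldots,z_n,z')\in I_{n+1}(H_{n+1})$. In this open set we choose $z_{n+1}\in T_{n+1}$ so that the longer tuple is generic.

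Let $h$ be the point of $\bigcap_nH_n$, and write $z_i=(x_i,g_i)$. For all $n\geq i$ we have $z_i\in\overline{S_1(H_n)}$, so $g_i=P(h,x_i)$ by continuity. Now take $i$ such that $h_j\in Wc_{ij}$ for all $j$. Since $x_{ij}\in c_{ij}^{-1}Wc_{ij}$, each $h_jx_{ij}h_j^{-1}$ belongs to $W^3$. Thus $g_i\in W^{3k}$, which contradicts $z_i\in T_i$.
\end{proof}

\section{Stationary independence}\label{sec:ind}

Let $M$ be a complete separable metric space, possibly discrete, and let $G\leq\iso(M)$ be closed. The following definition contains the part of the axioms of \cite{TZ,Li} that we need.

\begin{definition}\label{def:ind}
A \emph{stationary independence relation} for $G$ is a $G$-invariant relation $A\ind_CB$ on finite subsets of $M$, with $C\neq\emptyset$, that has the following properties.
\begin{itemize}
\item (Monotonicity) It is preserved when $A$ and $B$ are replaced by subsets.
\item (Existence) For all $A,B,C$ there is $g\in G_C$ with $A\ind_CgB$.
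\item (Stationarity) If $g\in G_C$, $A\ind_CB$ and $A\ind_CgB$, then some element of $G_{A\cup C}$ agrees with $g$ on $B$.
\item (Transitivity) If $C\subseteq B$ and $A\ind_BD$, then each of $A\ind_CB$ and $B\ind_CD$ implies $A\ind_CD$.
\end{itemize}
For a structure $M$ we take $G=\aut(M)$.
\end{definition}

In the random tournament, let $A\ind_CB$ mean that $A\cap B\subseteq C$ and all arcs between $A\setminus C$ and $B\setminus C$ point toward $B$. In the random poset, require that $A\cap B\subseteq C$ and that all comparabilities between $A$ and $B$ factor through $C$. For ordered examples see \cite{Li,BSWY}. In the Urysohn space, the Hilbert space and the measure algebra one uses free amalgamation, orthogonality and conditional independence over $C$, respectively.

\begin{proposition}\label{discrete}
If $M$ is countable and discrete and $G$ has a stationary independence relation, then $G$ has ample $3$-products.
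\end{proposition}

\begin{proof}
We verify the hypothesis of Lemma \ref{cyclelemma}. Let $y$ be exact, let $O$ be a neighborhood of $y$, and let $V$ be a neighborhood of the identity. We suppress the row index $i$. The sets $A,B$ and the elements $v_j$ below are common to all rows.

Put $s_0=1$ and $s_{j+1}=s_jy_j$ for $j\in\Z/4$. For a nonempty finite set $K$ put $K_j=s_j^{-1}K$, so that $y_jK_{j+1}=K_j$. Take $K$ so large that $O$ contains every array $y'$ for which $y_j'=y_j$ on $K_{j+1}$ in all rows. Choose a finite set $A$ that contains all the sets $K_j$ and satisfies $G_A\subseteq V$. Let $O'\subseteq O$ consist of the arrays $y'$ such that, in every row,
\begin{equation}\label{position}
y_j'=y_j\text{ on }K_{j+1},\qquad A\ind_{K_1}y_1'A,\qquad y_3'A\ind_{K_3}A.
\end{equation}
This set is open, and it is nonempty by existence and invariance. We show that each $y'\in O'$ is $V$-solvable.

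Let $\Omega=G_B$, where $B\supseteq A$ is finite. Choose $v_0,v_1,v_3,v_2\in G_A$, in this order, so that
\begin{equation}\label{diamond}
v_0B\ind_Av_1B,\quad v_1B\ind_Av_2B,\quad v_3B\ind_Av_2B,\quad v_0B\ind_Av_3B.
\end{equation}
By stationarity, all $r\in G_A$ with $B\ind_ArB$ lie in one double coset of $G_B$. Taking inverses, the same holds for all $r\in G_A$ with $rB\ind_AB$. Put $E=B\cup\bigcup_jy_j'B$. To obtain \eqref{cycle}, it is therefore enough to find $t_j\in G$ such that $t_jy_j'=t_{j+1}$ on $A$ for all $j$, and
\begin{equation}\label{diamond2}
t_0E\ind_{t_1A}t_1E,\quad t_1E\ind_{t_2A}t_2E,\quad t_3E\ind_{t_3A}t_2E,\quad t_0E\ind_{t_0A}t_3E.
\end{equation}

Put $t_0=1$. By existence, choose $t_1$ and then $t_2$ with
$$t_1=y_0'\text{ on }A,\quad E\ind_{t_1A}t_1E,\qquad t_2=t_1y_1'\text{ on }A,\quad E\cup t_1E\ind_{t_2A}t_2E.$$
By \eqref{position}, $t_j=s_j$ on $K_j$ for $j=1,2$, and $t_1A\ind_Kt_2A$. Since $t_2A\subseteq t_1E$, we also have $E\ind_{t_1A}t_2A$. Transitivity gives first $E\ind_Kt_2A$ and then $E\ind_Kt_2E$.

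Now go around the cycle in the other direction. Choose $u_3$ and then $u_2$ with
$$u_3y_3'=1\text{ on }A,\quad E\ind_Au_3E,\qquad u_2y_2'=u_3\text{ on }A,\quad E\cup u_3E\ind_{u_3A}u_2E.$$
By \eqref{position}, $u_j=s_j$ on $K_j$ for $j=2,3$, and $A\ind_Ku_3A$. Transitivity gives $E\ind_Ku_3A$ and then $E\ind_Ku_2E$.

Since $t_2u_2^{-1}\in G_K$, stationarity provides $g\in G_E$ with $gu_2=t_2$ on $E$. Put $t_3=gu_3$. Then $t_2y_2'=t_3$ and $t_3y_3'=t_0$ on $A$, and the last two relations in \eqref{diamond2} hold by invariance.
\end{proof}

We pass to metric spaces by the L\"owenheim--Skolem argument of \cite[Lemma 6.1]{Sa}.

\begin{proof}[Proof of Theorem \ref{independence}]
Write $G=\bigcup_nc_nW$, and suppose that for each finite $A$ there is $f_A\in G_A\setminus W^{18}$. By closing off in countably many steps, find a countable group $\Gamma\leq G$ and a countable dense $\Gamma$-invariant set $N\subseteq M$ such that:
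\begin{itemize}
\item $\Gamma$ contains all $c_n$, and all $f_A$ with $A\subseteq N$;
\item tuples from $N$ in the same $G$-orbit are in the same $\Gamma$-orbit;
\item the existence axiom for subsets of $N$ has witnesses in $\Gamma$.
\end{itemize}
Let $L$ be the closure of $\Gamma$ in the symmetric group of the discrete set $N$. Each element of $L$ extends uniquely to an isometry of $M$, and this isometry lies in $G$ because $G$ is closed. Thus $L$ is a subgroup of $G$.

The relation $\ind$ restricts to a stationary independence relation for $L$ on $N$. The set $W\cap L$ is symmetric, and $L=\bigcup_nc_n(W\cap L)$. By Proposition \ref{discrete} and Theorem \ref{abstract}, $L_A\subseteq W^{18}$ for some finite $A\subseteq N$. This is impossible, since $f_A\in L_A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{structures}]
In (1) the subgroups $G_A$ are open. For (2), the proof of \cite[Theorem 6.3]{Sa} uses local finiteness and the extension property only to find a finite $A$ with $G_A\subseteq W^{10}$. From that inclusion, homogeneity and weakly isolated sequences, it deduces that a fixed power of $W$ has nonempty interior. The deduction is unchanged, apart from the exponent, if $10$ is replaced by $18$.
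\end{proof}

Some topological assumption is necessary in (2). Let $M$ be a union of countably many circles of diameter $1$ at mutual distance $1$. Let $G=\mathbb T^\N\rtimes S_\infty$ act by rotating and permuting the circles. Declare $A\ind_CB$ if every circle that meets both $A$ and $B$ meets $C$. This is a stationary independence relation. However, a discontinuous endomorphism of $\mathbb T$, applied in every coordinate, gives a discontinuous endomorphism of $G$.

\section{The Gurari\u\i\ space}\label{sec:gurarij}

Let $G$ be the linear isometry group of $\Gu$, with the strong operator topology. For a linear map $T$ and a subspace $A$, write $\|T\|_A$ for the norm of the restriction of $T$ to $A$. We use two facts \cite{KS,Lu18}.
\begin{itemize}
\item[(G1)] Every finite-dimensional normed space embeds isometrically in $\Gu$.
\item[(G2)] If $A\subseteq\Gu$ is finite-dimensional, $e:A\to\Gu$ is a linear isometric embedding and $\eta>0$, then $\|g-e\|_A<\eta$ for some $g\in G$.
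\end{itemize}

\begin{proposition}\label{gurarij}
The group $G$ has ample $2$-products.
\end{proposition}

\begin{proof}
Let $y$ be exact, let $O$ be a neighborhood of $y$, and let $V$ be a neighborhood of the identity. Again we suppress the row index. Put $s_0=1$, $s_{j+1}=s_jy_j$ and $K_j=s_j^{-1}K$ for $j\in\Z/3$. Here $K$ is a nonzero finite-dimensional subspace, so large that for small $\varepsilon$ the conditions
\begin{equation}\label{near}
\|y_j'-y_j\|_{K_{j+1}}<\varepsilon
\end{equation}
in all rows imply $y'\in O$. Choose a finite-dimensional $A$ containing all $K_j$ of all rows, and $0<\delta<1$, such that $\|g-1\|_A<2\delta$ implies $g\in V$. Fix a small $\varepsilon<\delta/2$ such that
\begin{equation}\label{slack}
\frac{2s}{1+s}+\varepsilon\leq\delta,\qquad\text{where } s=\frac\delta2+\varepsilon.
\end{equation}
This is possible because $\delta/(1+\delta/2)<\delta$. Let $\Phi$ be the unit ball of $\Gu^*$. Call $(p,q)\in\Phi^2$ \emph{$j$-compatible} if $p\circ y_j=q$ on $K_{j+1}$.

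\begin{claim}\label{openset}
There is a nonempty open set $O'$ of arrays $y'$ that satisfy \eqref{near} and have the following property. For every $j$-compatible pair $(p,q)$ there is $f\in\Phi$ with $\|f-p\|_A\leq\varepsilon$ and $\|f\circ y_j'-q\|_A\leq\varepsilon$.
\end{claim}

\begin{proof}
Give $A\oplus A$ the seminorm $\sup|p(a)+q(a')|$, where the supremum is over $j$-compatible pairs. Both summands are isometric to $A$. Divide by the null space and embed the quotient in $\Gu$. We get isometric embeddings $e,e':A\to\Gu$ with $e\circ y_j=e'$ on $K_{j+1}$. By the Hahn--Banach theorem, each $j$-compatible pair equals $(f\circ e,f\circ e')$ on $A$ for some $f\in\Phi$. By (G2) we may assume that $\|e-1\|_A<\varepsilon/2$. The elements $y_j'$ with $\|y_j'-e'\|_A<\varepsilon/2$ form a nonempty open set and are as required.
\end{proof}

Fix $y'\in O'$. Call $(f_0,f_1,f_2)\in\Phi^3$ \emph{admissible} if
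\begin{equation}\label{admissible}
\|f_j\circ y_j'-f_{j+1}\|_A\leq\delta\quad\text{for all }j\in\Z/3.
\end{equation}

\begin{claim}\label{triple}
Every pair $(f_j,f_{j+1})$ that satisfies its inequality in \eqref{admissible} extends to an admissible triple.
\end{claim}

\begin{proof}
By cyclic symmetry assume $j=0$. Put $p=f_1\circ y_1'$ and $q=f_0$. For a unit vector $x\in K_0$, consider the four numbers
$$p(y_2x),\qquad f_1(y_1y_2x),\qquad f_0(y_0'y_1y_2x),\qquad q(x).$$
Since $y_0y_1y_2=1$, the consecutive differences are at most $\varepsilon$, $\delta$ and $\varepsilon$. Hence $\|p\circ y_2-q\|_{K_0}\leq2s$. Extend $\frac12(p\circ y_2-q)$ from $K_0$ to a functional $d$ of norm at most $s$, and put
\begin{equation}\label{correct}
p'=\frac{p-d\circ y_2^{-1}}{1+s},\qquad q'=\frac{q+d}{1+s}.
\end{equation}
The pair $(p',q')$ is $2$-compatible, and $\|p'-p\|$ and $\|q'-q\|$ are at most $2s/(1+s)$. Apply Claim \ref{openset} to $(p',q')$ and call the resulting functional $f_2$. By \eqref{slack}, the triple $(f_0,f_1,f_2)$ is admissible.
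\end{proof}

We show that $y'$ is $V$-solvable. Let $\Omega=\{g:\|g-1\|_B<3\eta\}$, where $B\supseteq A$ is finite-dimensional and $\eta<\delta/2$. Let $E$ be the span of $B$ and the spaces $y_j'B$. Give $E^3$ the seminorm $\sup|\sum_jf_j(b_j)|$, with the supremum over admissible triples, and embed the resulting normed space in $\Gu$. By Claim \ref{triple}, we obtain isometric embeddings $e_0,e_1,e_2:E\to\Gu$ such that, for $b,b'\in B$,
\begin{equation}\label{pairnorm}
\|e_jy_j'b+e_{j+1}b'\|=\sup\{|f(b)+f'(b')|:f,f'\in\Phi,\ \|f-f'\|_A\leq\delta\}.
\end{equation}

The conclusion of Claim \ref{triple} is trivially true when all $y_j'$ are replaced by $1$. The same construction therefore gives isometric embeddings $d_0,d_1,d_2:B\to\Gu$, independent of the row, for which $\|d_jb+d_{j+1}b'\|$ equals the right side of \eqref{pairnorm}.

Choose $t_j,v_j\in G$ with $\|t_j-e_j\|_E<\eta$ and $\|v_j-d_j\|_B<\eta$. Since $\|d_j-d_0\|_A\leq\delta$, we have $v_0^{-1}v_j\in V$. The map
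$$d_jb+d_{j+1}b'\mapsto e_jy_j'b+e_{j+1}b'$$
is a linear isometry, so it is within $\eta$ of some $g\in G$. Then $(t_jy_j')^{-1}gv_j$ and $(gv_{j+1})^{-1}t_{j+1}$ belong to $\Omega$. This gives \eqref{cycle}, and Lemma \ref{cyclelemma} applies.
\end{proof}

\begin{proposition}\label{variants}
The affine homeomorphism group of the Poulsen simplex and the groups $\iso(\U)$ and $\iso(\U_1)$ have ample $2$-products.
\end{proposition}

\begin{proof}
We follow the preceding proof, changing the set $\Phi$ and the correction \eqref{correct}.

The first group is the group of unital linear isometries of the space of continuous affine real functions on the Poulsen simplex. This space satisfies (G1) and (G2) for finite-dimensional order unit spaces and unital isometries \cite{Lu18}. Let all subspaces contain the unit, and let $\Phi$ be the set of states. The normed spaces constructed above are now spaces of functions on sets of tuples of states. So they are order unit spaces, all embeddings are unital, and states on them extend to states on the whole space.

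In Claim \ref{triple}, the functional $p\circ y_2-q$ vanishes at the unit. By the Hahn--Banach theorem and the Jordan decomposition, it agrees on $K_0$ with $d^+-d^-$, where $d^+$ and $d^-$ are positive and have the same norm, at most $s$. Adding a common positive functional, we make this norm equal to $s$. Now use
$$p'=\frac{p+d^-\circ y_2^{-1}}{1+s},\qquad q'=\frac{q+d^+}{1+s}.$$
These states are $2$-compatible and satisfy the same estimates as before.

For $\U$ and $\U_1$, use nonempty finite sets instead of subspaces. Let $\Phi$ consist of the $1$-Lipschitz functions with values in $\R$ or $[0,1]$, respectively, and read $\|\cdot\|_A$ as the uniform distance on $A$. Replace direct sums by disjoint unions, where the distance between $b$ in the $j$th copy and $b'$ in the $l$th copy is $\sup|f_j(b)-f_l(b')|$. Points at distance zero are identified. Universality and homogeneity replace (G1) and (G2), and extension of Lipschitz functions replaces the Hahn--Banach theorem. The analogue of \eqref{pairnorm} holds with $|f(b)-f'(b')|$ on the right.

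In Claim \ref{triple}, put $r=\frac12(p\circ y_2+q)$ and use
$$p'=\max\big(p-s,\min(r\circ y_2^{-1},p+s)\big),\qquad q'=\max\big(q-s,\min(r,q+s)\big).$$
These functions belong to $\Phi$, and $p'\circ y_2=r=q'$ on $K_0$. They differ from $p$ and $q$ by at most $s\leq 2s/(1+s)$.
\end{proof}

Together with Theorem \ref{abstract}, this proves Theorem \ref{main}(2).

\section{The Cuntz algebra and the hyperfinite factor}\label{sec:algebras}

A separable unital C*-algebra $D\neq\mathbb C$ is \emph{strongly self-absorbing} if the map $x\mapsto x\otimes1$ is approximately unitarily equivalent to an isomorphism $D\to D\otimes D$. In this section $D$ is either such an algebra or $\hyp$. We write $\|\cdot\|$ for the operator norm. We write $\|\cdot\|_*$ for the operator norm in the first case and for the trace norm $\|\cdot\|_2$ in the second. The group $\aut(D)$ has the topology of pointwise $\|\cdot\|_*$-convergence.

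Let $\M\supseteq D$ be the norm or tracial ultrapower of $D$, respectively, along a free ultrafilter on $\N$. Tensor products of copies of $\hyp$ are von Neumann tensor products. We use the following facts, which are classical for $\hyp$. For C*-algebras, (D1) is in \cite[Section 1]{TW}, and (D2) follows from \cite{Wi,JS}.
\begin{itemize}
\item[(D1)] $D\cong D\otimes D\cong D^{\otimes\infty}$, and all automorphisms of $D$ are approximately inner. In the C*-case, $D$ is simple and nuclear.
\item[(D2)] There is a unital $*$-homomorphism into $D$ from
$$Z_{2,3}=\{f\in C([0,1],M_2\otimes M_3):f(0)\in1\otimes M_3,\ f(1)\in M_2\otimes1\}.$$
\end{itemize}
The usual diagonal argument gives two consequences of (D1).
\begin{itemize}
\item[(D3)] The commutant in $\M$ of any $\|\cdot\|_*$-separable set contains a unital copy of $D$.
\item[(D4)] If $D_1\subseteq\M$ is a unital copy of $D$ and $\iota:D_1\to D_1'\cap\M$ is a unital embedding, then $D_1$ and $\iota(D_1)$ generate a copy of $D_1\otimes D_1$. There is a unitary $S\in\M$ with $SxS^*=\iota(x)$ and $S\iota(x)S^*=x$ for all $x\in D_1$.
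\end{itemize}

We will solve the equations required for ample products in two stages. One conjugate solves them up to unitaries close to $1$ in operator norm. Twenty more conjugates remove this error. We begin with a lemma that is needed only for $\hyp$.

\begin{lemma}\label{quasicentral}
For all $n$ and $\eta>0$ there is $\gamma>0$ with the following property. If $q\in\hyp$ is a projection and $e_1,\ldots,e_n\in\hyp$ are unitaries with $\|[q,e_i]\|_2<\gamma$, then there is a self-adjoint $q'\in\hyp$ with $\|q'-q\|_2<\eta$ and $\|[q',e_i]\|<\eta$ for all $i$.
\end{lemma}

\begin{proof}
Otherwise, counterexamples with $\gamma\to0$ define elements $q,e_i\in\ell^\infty(\hyp)$ such that $[q,e_i]$ lies in the closed ideal $J$ of $\|\cdot\|_2$-null sequences. A quasicentral approximate unit of $J$ \cite{Ar} contains a positive contraction $p$ with $\|[p,e_i]\|<\eta/3$ and $\|(1-p)[q,e_i]\|<\eta/3$ for all $i$. Put $q'=(1-p)q(1-p)$. Then $\|[q',e_i]\|<\eta$ and $q'-q\in J$. All sufficiently late coordinates of $q'$ contradict the choice of the counterexamples.
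\end{proof}

\begin{lemma}\label{flip}
Let $a_1,\ldots,a_n\in D$ be unitaries, let $F$ be a finite subset of the unit ball of $D$, and let $\rho,\varepsilon>0$. There are open sets $U_i\ni\Ad a_i$ with the following property. Whenever $b_i,b_i'\in D$ are unitaries with $\Ad b_i,\Ad b_i'\in U_i$, there is a unitary $\sigma\in D\otimes D$ such that
$$\|\sigma(x\otimes1)\sigma^*-1\otimes x\|_*<\rho\quad(x\in F),\qquad\|[\sigma,b_i\otimes b_i']\|<\varepsilon\quad(i\leq n).$$
\end{lemma}

\begin{proof}
The flip of $D\otimes D$ is approximately inner and fixes $a_i\otimes a_i$. In the C*-case we can thus choose $\sigma$ satisfying both conditions for $b_i=b_i'=a_i$. The second condition says that $\Ad b_i\otimes\Ad b_i'$ moves $\sigma$ by less than $\varepsilon$, so it persists on suitable neighborhoods $U_i$.

For $\hyp\cong\hyp\otimes\hyp$, take $\gamma$ from Lemma \ref{quasicentral} with $\eta=\min(\varepsilon,\rho)/(4\pi)$. Let $\sigma_0=e^{\im\pi q}$, with $q$ a projection, be the symmetry that implements the flip of $A\otimes A$ for a matrix subalgebra $A\subseteq\hyp$. As $A$ increases to $\hyp$, the automorphisms $\Ad\sigma_0$ converge to the flip. So we may assume that $\sigma_0$ satisfies the first condition with $\rho/2$, and that $\|[q,a_i\otimes a_i]\|_2<\gamma$. Choose $U_i$ so that the last inequality also holds for $b_i\otimes b_i'$.

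Lemma \ref{quasicentral}, applied to the unitaries $b_i\otimes b_i'$, gives $q'$. Put $\sigma=e^{\im\pi q'}$. Then $\|\sigma-\sigma_0\|_2<\pi\eta$ and $\|[\sigma,b_i\otimes b_i']\|<\pi\eta$, as needed.
\end{proof}

The next lemma is the second stage. The elements $b_j$ in it are arbitrary, while the conjugators do not depend on them.

\begin{lemma}\label{absorb}
For every $\theta>0$ there is $\varepsilon>0$ with the following property. For every unital copy $D_1\subseteq\M$ of $D$ there are unitaries $w_1,\ldots,w_{20}\in\M$ with $\|w_j-1\|<\theta$ such that, for all unitaries $u,b_1,\ldots,b_{20}\in D_1$ with $\|u-1\|<\varepsilon$, there are unitaries $c,c_1,\ldots,c_{20}\in D_1'\cap\M$ with
$$\prod_{j=1}^{20}w_jb_jc_jw_j^*=u\,b_1\cdots b_{20}\,c.$$
\end{lemma}

\begin{proof}
Write $e_{rr'}$ for the matrix units of $M_2$. The rank one projections form a $2$-sphere in the affine space of Hermitian matrices of trace one. So there are skew-Hermitian $X_1,\ldots,X_4\in M_2$ of norm less than $\theta$ such that the projections $P_r=e^{X_r}e_{22}e^{-X_r}$ form a basis of the Hermitian matrices. By the inverse function theorem, there are $\tau>0$ and continuous functions $s_r:[-\tau,\tau]\to\R$ with $s_r(0)=0$ and
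\begin{equation}\label{utwo}
\exp(\im\lambda e_{11})=\prod_{r=1}^4\exp(\im s_r(\lambda)P_r)\qquad(|\lambda|\leq\tau).
\end{equation}
Choose $\varepsilon$ so that $\|u-1\|<\varepsilon$ implies $u=e^{\im a}$ with $a=a^*$ and $\|a\|\leq\tau$.

Take $\iota$ and $S$ as in (D3) and (D4). By (D2) and (D3), there is a unital homomorphic image $Z\subseteq\M$ of $Z_{2,3}$ that commutes with $D_1$, $\iota(D_1)$ and $S$. Fix continuous functions $g,\kappa:[0,1]\to[0,1]$ such that $g(t)+g(1-t)=1$, $\kappa(0)=0$, and $\kappa=1$ on the support of $g$.

There are $*$-homomorphisms $\varphi_1,\ldots,\varphi_5:C_0((0,1],M_2)\to Z$ for which the elements $g_l=\varphi_l(ge_{11})$ commute and sum to $1$. Two of them come from the cone $C_0((0,1],M_2\otimes1)\subseteq Z_{2,3}$, using the two orderings of the basis of $\mathbb C^2$. The other three come from $2\times2$ corners of the cone $C_0([0,1),1\otimes M_3)$, with $t$ replaced by $1-t$, and with $e_{11}$ sent to each diagonal matrix unit in turn.

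Twist these homomorphisms by $S$, putting
$$\psi_l(fe_{rr})=\varphi_l(fe_{rr}),\qquad\psi_l(fe_{21})=S\varphi_l(fe_{21}),\qquad\psi_l(fe_{12})=S^*\varphi_l(fe_{12}).$$
Each $\psi_l$ is a $*$-homomorphism. Let $w_1,\ldots,w_{20}$ list the unitaries $w_{l,r}=\exp\psi_l(\kappa X_r)$ in lexicographic order. They satisfy $\|w_j-1\|<\theta$.

\begin{claim}
If $u\in D_1$ is a unitary with $\|u-1\|<\varepsilon$, then $u=\prod_{j=1}^{20}w_jd_jw_j^*$ for some unitaries $d_j\in D_1'\cap\M$.
\end{claim}

\begin{proof}
Write $u=e^{\im a}$ as above, and let $\Sigma$ be the spectrum of $a$. Put $a_1=a$ and $a_2=\iota(a)$. For $F\in C(\Sigma)$ we have $F(a_r)\psi_l(fe_{rr'})=\psi_l(fe_{rr'})F(a_{r'})$. Hence the formula
$$\Psi_l(fe_{rr'}\otimes F)=\psi_l(fe_{rr'})F(a_{r'})$$
defines a $*$-homomorphism on $C_0((0,1],M_2)\otimes C(\Sigma)=C_0((0,1]\times\Sigma,M_2)$. In the unitization of this algebra we have, as functions of $(t,\lambda)$,
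$$\exp(\im\lambda g(t)e_{11})=\prod_{r=1}^4e^{\kappa(t)X_r}\exp\big(\im s_r(\lambda g(t))e_{22}\big)e^{-\kappa(t)X_r}.$$
Indeed, both sides are $1$ where $g(t)=0$, and elsewhere this is \eqref{utwo}. Applying $\Psi_l$ gives
$$\exp(\im ag_l)=\prod_{r=1}^4w_{l,r}d_{l,r}w_{l,r}^*.$$
The unitaries $d_{l,r}$ lie in the C*-algebra generated by $Z$ and $\iota(D_1)$, so they commute with $D_1$. Finally, $\prod_{l=1}^5\exp(\im ag_l)=u$.
\end{proof}

For $b\in D_1$, the element $b\iota(b)$ commutes with $S$ and with $Z$, and hence with every $w_j$. Put
$$p_j=b_1\cdots b_j\,\iota(b_1\cdots b_j),\qquad c_j=\iota(b_j)p_j^*d_jp_j.$$
Conjugation by $p_j$ preserves $D_1$, so $c_j\in D_1'\cap\M$. With $p_0=1$ we have $w_jb_jc_jw_j^*=p_{j-1}^*w_jd_jw_j^*p_j$. The product of these elements is $up_{20}$, so we can take $c=\iota(b_1\cdots b_{20})$.
\end{proof}

\begin{proposition}\label{algebras}
The group $\aut(D)$ has ample $21$-products.
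\end{proposition}

\begin{proof}
Index the factors by $j=0,\ldots,20$. Let $H$ be an open neighborhood of the identity in $\aut(D)^{21}$. Choose $\rho>0$ and a finite subset $F$ of the unit ball of $D$ such that $H$ contains all tuples of automorphisms that move each element of $F$ by less than $\rho$ in $\|\cdot\|_*$. Take $\varepsilon$ from Lemma \ref{absorb} for $\theta=\rho/2$.

The points of $S_n(\{1\})$ whose coordinates $x_{i0}$ are inner are dense in $S_n(\{1\})$. Fix such a point, with $x_{i0}=\Ad a_i$, and take the sets $U_i$ from Lemma \ref{flip}. The point belongs to the open set
$$O=\{(x_i,g_i)_{i\leq n}: x_{i0}\in U_i\text{ and }g_i(x_{i1}\cdots x_{i,20})^{-1}\in U_i\text{ for all }i\}.$$
It is enough to prove that $O\subseteq\overline{S_n(H)}$. By density we need only consider points of $O$ of the form
$$x_{ij}=\Ad b_{ij},\qquad g_i=\Ad(b_i'b_{i1}\cdots b_{i,20}),$$
where $\Ad b_{i0}$ and $\Ad b_i'$ belong to $U_i$.

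Let $\sigma$ be given by Lemma \ref{flip} for $b_{i0}$ and $b_i'$. Take $\iota:D\to D'\cap\M$ and $S$ as in (D3) and (D4), and identify $D\otimes D$ with the algebra $D_1$ generated by $D$ and $\iota(D)$. Put $w_0=S\sigma$ and $c_{i0}=\iota(b_i')$. Then $\|w_0xw_0^*-x\|_*<\rho$ for $x\in F$. Since $\sigma$ commutes with $b_{i0}\iota(b_i')$ up to $\varepsilon$ in norm, we have
$$w_0b_{i0}c_{i0}w_0^*=b_i'\,\iota(b_{i0})\,u_i^*$$
for unitaries $u_i\in D_1$ with $\|u_i-1\|<\varepsilon$.

Apply Lemma \ref{absorb} to $D_1$. It gives $w_1,\ldots,w_{20}$, independent of $i$, and unitaries $c_{ij},c_i\in D'\cap\M$ such that
\begin{equation}\label{final}
\prod_{j=0}^{20}w_jb_{ij}c_{ij}w_j^*=b_i'b_{i1}\cdots b_{i,20}\cdot\iota(b_{i0})c_i\qquad(i\leq n).
\end{equation}
Represent $w_j$ and $c_{ij}$ by sequences of unitaries $w_j^{(m)}$ and $c_{ij}^{(m)}$ in $D$. Along the ultrafilter, the tuple $h^{(m)}=(\Ad w_j^{(m)})_j$ eventually belongs to $H$, and $x_{ij}^{(m)}=\Ad(b_{ij}c_{ij}^{(m)})$ converges to $x_{ij}$. The last factor $\iota(b_{i0})c_i$ in \eqref{final} commutes with $D$, so $P(h^{(m)},x_i^{(m)})$ converges to $g_i$. Thus the given point lies in $\overline{S_n(H)}$.
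\end{proof}

Theorem \ref{main}(1) now follows from Theorem \ref{abstract}.

\section{Questions}\label{sec:questions}

We make no claim that the exponents above are optimal. The proof of Theorem \ref{abstract} diagonalizes against countably many translates, which leaves the following open.

\begin{question}
Let $M$ be a countable homogeneous structure with a stationary independence relation. Is every subgroup of $\aut(M)$ of index less than $2^{\aleph_0}$ open?
\end{question}

Section \ref{sec:algebras} uses unitaries that are far from $1$ but induce automorphisms close to the identity. It therefore does not apply to the unitary group itself.

\begin{question}
Is the unitary group of $\hyp$, with the strong topology, Steinhaus?
\end{question}

\begin{question}
Does the homeomorphism group of the Hilbert cube have ample $k$-products for some $k$?
\end{question}

\end{document}
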